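\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\irr}{\mathrm{Irr}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\vac}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{maincoro}{Main Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Exceptional groups and orbifolds of lattice VOAs]{Exceptional groups and extra automorphisms of orbifolds of lattice vertex operator algebras}
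\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we determine the largest rank in which the method used to build the moonshine module can produce a simple group from a lattice isometry of odd prime order.
We construct three vertex operator algebras, of central charges $54$, $40$ and $42$, whose automorphism groups are $2\times F_4(3)$, $\Spin_7(5)$ and $2\times G_2(7)$.
Their lowest primary spaces are the minimal representations of these groups, and their irreducible modules form the natural modules $3^{25}$, $5^8$ and $7^7$ under fusion.
We also prove a bound on the rank that holds for all lattices and all finite orbifold groups. It shows that the three examples are extremal and that $54$ is the maximum.
\end{abstract}

\maketitle

\section{Introduction}
The moonshine vertex operator algebra (VOA) is obtained from the Leech lattice VOA by taking the fixed points of an involution and adjoining part of a twisted module.
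The lattice accounts only for a local subgroup of the Monster.
The whole group appears once one more automorphism, the triality, is added (\cite{FLM}).
The same VOA arises from isometries of order $3$, $5$, $7$ and $13$ (\cite{CLS,ALY}).
One would like to know which other finite simple groups are created by this mechanism, and how large the lattice can be.

For the prime $2$, the Barnes--Wall lattices of rank $8$, $16$ and $32$ lead to the groups $O^+_{10}(2)$, $2^{16}.\Omega^+_{10}(2)$ and $2^{27}.E_6(2)$ (\cite{Gr,Sh04,Sh14}).
For an odd prime $p$, Lam and Shimakura \cite{LS} found an analogue of the triality. They also classified the rootless even lattices $L$, with a fixed-point free isometry $g$ of order $p$, for which $V_L^{\hat g}$ has automorphisms not coming from $V_L$.
In their classification, an automorphism can send an eigenspace of $\hat g$ in $V_L$ into a twisted module only if $L$ is a coinvariant lattice of the Leech lattice.
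The determination of the corresponding groups was completed by Kondo \cite{Ko}, and some composite orders are treated in \cite{CL}.
For non-cyclic orbifolds of holomorphic VOAs, a criterion excluding such automorphisms is given in \cite{CDLR}.

In this article, we show that for odd primes the mechanism continues well beyond the Leech lattice, and we find where it stops.
Let $L$ be an even lattice of rank $c$ and let $g$ be a fixed-point free isometry of $L$ of odd prime order $p$.
Let $K$ be a finite group of automorphisms of $V_L$ which preserves $\h=\C\otimes_\Z L$ and has a lift $\hat g$ of $g$ in its center.
By a \emph{twisted extension} of $V_L^K$ we mean a simple $\Z_p$-graded VOA
\[
U=\bigoplus_{s\in\Z_p}U^s,\qquad U^0=V_L^K,
\]
in which each $U^s$ is a non-zero $V_L^K$-submodule of an irreducible $\hat g^s$-twisted $V_L$-module.
Let $z$ be the automorphism acting on $U^s$ as $e^{2\pi\sqrt{-1}s/p}$.
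We call an automorphism of $U$ \emph{extra} if it does not normalize $\langle z\rangle$.
The moonshine VOA is an example, with $K=\langle\hat g\rangle$.
Our first theorem gives three new ones.

\begin{maintheorem}
For $p=3,5,7$, there are a rootless even lattice $L$ of rank $c$, an extraspecial $p$-group $E\subset\Aut(V_L)$ and a strongly rational twisted extension $U$ of $V_L^E$ such that the following hold, with the data in Table \ref{T:main}.
\begin{enumerate}[{\rm (i)}]
\item $\Aut(U)$ is isomorphic to $2\times F_4(3)$, $\Spin_7(5)$ and $2\times G_2(7)$, respectively.
\item In weights less than $\varepsilon$, the VOA $U$ coincides with its Virasoro subVOA. The space $P_\varepsilon$ of primary vectors of weight $\varepsilon$ is a non-trivial irreducible representation of the least possible degree of the derived subgroup of $\Aut(U)$.
\item Every irreducible $U$-module is a simple current. Under the fusion product they form the irreducible $\F_p\Aut(U)$-module $3^{25}$, $5^8$ and $7^7$, respectively.
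\end{enumerate}
\end{maintheorem}

\begin{table}[ht]
\caption{The three VOAs}\label{T:main}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$p$&$c$&$E$&$\Aut(U)$&$\varepsilon$&$\dim P_\varepsilon$\\ \hline\hline
$3$&$54$&$3^{1+6}$&$2\times F_4(3)$&$3$&$6643=29+2240+4374$\\ \hline
$5$&$40$&$5^{1+2}$&$\Spin_7(5)$&$2$&$651=7+144+500$\\ \hline
$7$&$42$&$7^{1+2}$&$2\times G_2(7)$&$2$&$344=2+48+294$\\ \hline
\end{tabular}
\end{table}

The three summands in the last column come from the Heisenberg VOA, the minimal vectors of $L$ and the twisted modules, as in $196883=299+98280+98304$.

\begin{maincoro}
Let $\iota$ be the central involution of $\Aut(U)$.
The automorphism group of $U^\iota$ is the simple group $F_4(3)$, $\Omega_7(5)$ and $G_2(7)$, respectively.
\end{maincoro}

The groups $F_4(3)$ and $G_2(7)$ are not involved in the Monster, because their orders are divisible by $73$ and $43$, respectively.
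The realization of prescribed finite groups on holomorphic VOAs is the subject of \cite{FG}.
In Main Theorem 1 the group is not prescribed: the lattice supplies only a subgroup of a parabolic subgroup, and the central charge is far below the degree of any non-trivial representation of the simple group.

Our second theorem imposes no further condition on $L$ or $K$.

\begin{maintheorem}
Let $p$ be an odd prime and let $U$ be a twisted extension of $V_L^K$.
Suppose that the conjugates of $z$ in $\Aut(U)$ do not all commute with each other.
Then
\[
c\le 54\quad\text{if }p=3,\qquad c\le\frac{48p}{p+1}\quad\text{if }p\ge5.
\]
\end{maintheorem}

Since $p-1$ divides $c$, equality in the second bound requires $p=5$ or $7$.
The two theorems therefore give the following.

\begin{maincoro}
The bound in Main Theorem 2 is attained if and only if $p\in\{3,5,7\}$.
In particular, for odd $p$, the largest central charge of a twisted extension whose automorphism group has no non-trivial abelian normal $p$-subgroup is $54$.
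\end{maincoro}

For the existence part, we use lattices spanned by quadratic phase functions on $\F_p^d$.
They are cyclotomic analogues of the Barnes--Wall lattices (cf.\ \cite{NRS}). Orbifolds of the Barnes--Wall lattice theories by extraspecial $2$-groups were studied in \cite{KRR,JT} in order to obtain large spectral gaps.
The orbifold $V_L^E$ itself has no automorphisms moving $V_L$.
However, $U$ has a second description in terms of a lattice $N$ containing a root lattice of type $A_{p-1}^n$.
We prove that the triality of \cite{LS} on $V_N$ can be transported to $U$ (Theorem \ref{T:extra}).
We also compute the centralizer of $z$ (Proposition \ref{P:cent}), and then identify the group by the classification of finite simple groups (Theorem \ref{T:group}).
No computer calculation is needed.

For the bound, we show that $U^0$ can be recovered from the action of a single vector of weight $3$, or of weight $2$ if $p\ge5$ (Proposition \ref{P:detect}).
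We do not classify the twisted extensions with extra automorphisms in the ranks allowed by the bound.

The article is organized as follows.
Section 2 collects facts on cyclotomic lattices, orbifolds and lifts of isometries.
In Section 3, we define a canonical extension of $V_X^{\hat g}$ by modules of twisted type.
In Section 4, we construct the lattices.
In Section 5, we define $U$ and determine the centralizer of $z$.
In Section 6, we construct an extra automorphism.
Main Theorem 1 and Main Corollary 1 are proved in Section 7, and Main Theorem 2 in Section 8.

\medskip
\begin{center}
{\bf Notations}\\[4pt]
\begin{small}
\begin{tabular}{ll}
$\zeta$, $\OO$, $\theta$& $\zeta=e^{2\pi\sqrt{-1}/p}$, $\OO=\Z[\zeta]$, $\theta=1-\zeta$.\\
$\chi$& the generator $-(\theta\bar\theta)^{-1}$ of $\theta^{-2}\OO$.\\
$\varepsilon$& the conformal weight $c(p+1)/24p$ of a $\hat g^s$-twisted module.\\
$X^*$, $\mathcal D(X)$& the dual lattice of $X$, and $X^*/X$.\\
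$O_g(X)$& the centralizer of $g$ in the isometry group of $X$.\\
$\sigma_v$& the automorphism $\exp(-2\pi\sqrt{-1}v_{(0)})$, $v\in\h$.\\
$\hat h$, $\vartheta$& the lifts of $h\in O_g(X)$ and of $-1$ fixed in Section \ref{S:lift}.\\
$\irr(V)$& the set of isomorphism classes of irreducible $V$-modules.\\
$\tilde V_X$, $Z$, $Q_X$& the VOA and the groups defined in Section 3.\\
$C_a$, $[k_0,\dots,k_6]$& the codes and the lattices defined in Section \ref{S:lat}.
\end{tabular}
\end{small}
\end{center}

\section{Preliminaries}
Throughout the article, $p$ is an odd prime and lattices are positive-definite.

\subsection{Cyclotomic lattices}
A lattice $X$ with a fixed-point free isometry $g$ of order $p$ is an $\OO$-module on which $\zeta$ acts as $g$. We call it an \emph{$\OO$-lattice}.
An integral $\OO$-lattice is even, because the norm modulo $2$ is a $g$-invariant linear form and $X=\theta X+2X$.

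We equip $\Q(\zeta)$ with the form $(a|b)=p^{-1}\mathrm{Tr}(\theta\bar\theta a\bar b)$.
Then $\OO$ is the root lattice of type $A_{p-1}$ with base $\{\zeta,\dots,\zeta^{p-1}\}$, the isometry $g$ is a Coxeter element, and $\OO^*=\theta^{-1}\OO$.
The Weyl vector is $p\chi$.
Set
\[
\mu_{-2}=\frac{p^2-1}{12p},\qquad \mu_{-1}=\frac{p-1}{p},\qquad \mu_0=2 .
\]

\begin{lemma}\label{L:short}
\begin{enumerate}[{\rm (1)}]
\item For $j=-2,-1,0$, the minimum norm of $\theta^j\OO\setminus\theta^{j+1}\OO$ is $\mu_j$.
In each non-zero coset of $\theta^{j+1}\OO$ in $\theta^j\OO$, the vectors of norm $\mu_j$ form at most one $\langle g\rangle$-orbit.
For $j=-1$, only two cosets contain such vectors.
\item If $p=3$, then $\theta\OO$ has minimum norm $6$ and $6$ minimal vectors.
If $p\ge5$, then it has minimum norm $4$ and $p(p-1)(p-3)/4$ minimal vectors.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $\Q(\zeta)$ with the space of rational vectors $(y_k)_{k\in\F_p}$ of sum zero, so that $g$ is a cyclic shift.
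The coset of $y\in\OO$ modulo $\theta\OO$ is given by $\sum ky_k\bmod p$.
This gives (2) and the case $j=0$. The case $j=-1$ describes the $2p$ minimal vectors of $A_{p-1}^*$.

The cosets of $\theta^{-1}\OO$ in $\theta^{-2}\OO$ are given by the conditions $y_{k+1}-y_k\in a/p+\Z$ for all $k$, where $a\in\F_p$.
If $a\ne0$, then the $y_k$ are distinct and their differences lie in $p^{-1}\Z$.
Hence the norm is at least $\mu_{-2}$, with equality exactly when the $py_k$ are the integers from $-(p-1)/2$ to $(p-1)/2$.
There are $p$ such vectors for each $a$.
\end{proof}

\subsection{Orbifolds and simple current extensions}\label{S:facts}
A VOA is \emph{strongly rational} if it is simple, rational, $C_2$-cofinite, self-dual and of CFT-type.
Let $V$ be strongly rational. We use the following known results.

\begin{enumerate}[(A)]
\item Let $G\subset\Aut(V)$ be finite and solvable. Then $V^G$ is strongly rational (\cite{Mi,CM}), and its pointwise stabilizer in $\Aut(V)$ is $G$ (\cite{DJX}).
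The multiplicity spaces of the irreducible representations of $G$ in $V$ are inequivalent irreducible $V^G$-modules (\cite{DM97}), and their fusion rules are those of the representations of $G$ (\cite{Mc}).
Each irreducible $V^G$-module occurs in an irreducible $h$-twisted $V$-module for some $h\in G$, which is unique up to conjugacy (\cite{DRX}).
\item An automorphism of $V^G$ which permutes the irreducible $V^G$-modules occurring in $V$ extends to an automorphism of $V$ normalizing $G$ (\cite[Theorem 4.1]{CDLR}).
\item Suppose that all irreducible $V$-modules are simple currents, and that all of them except $V$ have positive conformal weight.
Then the conformal weight modulo $\Z$ is a non-degenerate quadratic form on the abelian group $\irr(V)$.
For a totally isotropic subgroup $J$, the sum $V_J$ of its members is a strongly rational VOA with $\irr(V_J)=J^\perp/J$ (\cite{EMS}).
This extension of $V$ is unique up to isomorphism (\cite{DM04}).
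An automorphism of $V$ lifts to $V_J$ if and only if it preserves $J$, and two lifts differ by a character of $J$ (\cite[Theorem 3.3]{Sh04}).
\end{enumerate}

\subsection{Lifts of isometries}\label{S:lift}
Let $X$ be an even $\OO$-lattice.
The automorphisms of $V_X$ preserving $\h$ form an extension of $O(X)$ by the torus $\{\sigma_v\mid v\in\h/X^*\}$. This is all of $\Aut(V_X)$ if $X$ is rootless (\cite{DN}).

Fix a lift $\xi$ of $-g$.
Since $1+\zeta$ is a unit of $\OO$, the map $1+g$ is bijective on $\h/X^*$.
Hence all lifts of $-g$ are conjugate under the torus, and each $h\in O_g(X)$ has a unique lift $\hat h$ commuting with $\xi$.
The map $h\mapsto\hat h$ is a homomorphism. We write $\vartheta$ for the lift of $-1$.

A lift of $-g$ can be restricted to a full $\OO$-sublattice and extended to an even $\OO$-overlattice.
By uniqueness, the resulting lifts $\hat h$ are compatible whenever $h$ preserves both lattices.

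\section{Extensions of $V_X^{\hat g}$ by modules of twisted type}
In this section, $X$ is an even $\OO$-lattice of rank $c$ such that
\begin{equation}\label{Eq:as}
\theta X^*\subsetneq X\qquad\text{and}\qquad \varepsilon=\frac{c(p+1)}{24p}\in\Z .
\end{equation}
An irreducible $V_X^{\hat g}$-module has \emph{type} $s\in\Z_p$ if it occurs in a $\hat g^s$-twisted $V_X$-module.
By \cite[Theorems 4.11 and 5.3]{La} (see also \cite[Section 3.3]{LS}), statement (C) applies to $V_X^{\hat g}$, and $\irr(V_X^{\hat g})\cong\mathcal D(X)\times\Z_p^2$ is a quadratic space over $\F_p$.
Let $V_X(1)$ be the $\zeta$-eigenspace of $\hat g$ in $V_X$.
The type is a linear form with kernel $V_X(1)^\perp$, and $V_X(1)^\perp/\langle V_X(1)\rangle=\mathcal D(X)$.

The involution $\vartheta$ fixes $V_X(1)$, preserves the type, and acts as $-1$ on $\mathcal D(X)$.
Its fixed subspace in $\irr(V_X^{\hat g})$ is therefore a hyperbolic plane.
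One isotropic line in this plane is $\langle V_X(1)\rangle$. Let $J_X$ be the other one.

\begin{definition}
Let $\tilde V_X$ be the extension of $V_X^{\hat g}$ associated with $J_X$.
Let $z$ be the automorphism acting as $\zeta^s$ on its component of type $s$, and set $Z=\langle z\rangle$.
\end{definition}

For $h\in O_g(X)$, the automorphism $\hat h$ commutes with $\vartheta$ and $\hat g$. Hence it lifts to $\tilde V_X$, and its lifts commute with $z$.

Let $s\neq0$. By \cite{Le,DL}, an irreducible $\hat g^s$-twisted $V_X$-module has the form $M(1)[g^s]\otimes T$ and has conformal weight $\varepsilon$.
Here $T$ is an irreducible projective representation $\alpha\mapsto e_\alpha$ of $X$ of dimension $|X/\theta X^*|^{1/2}$, in which
\begin{equation}\label{Eq:comm}
e_\alpha e_\beta=\exp\big(\pm2\pi\sqrt{-1}\,((1-g^s)^{-1}\alpha|\beta)\big)\,e_\beta e_\alpha .
\end{equation}
The sign depends only on conventions.
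The vertex operator of $e^\beta$ is the tensor product of an operator on $M(1)[g^s]$ with $e_\beta$.
The component of $\tilde V_X$ of type $s$ is the part of integral weight of such a module.
Since $\varepsilon\in\Z$, it contains the top level, which we denote by $T_s$.

\begin{lemma}\label{L:Q}
For $v\in\theta^{-1}X$, the automorphism $\sigma_v$ of $V_X^{\hat g}$ lifts to $\tilde V_X$.
These lifts form an extraspecial $p$-group $Q_X$ with center $Z$ and $Q_X/Z\cong\theta^{-1}X/X^*$, and $Q_X$ is irreducible on each $T_s$.
Lifts of $\sigma_v$ and $\sigma_{v'}$ commute if and only if $(v|\theta v')\in\Z$.
\end{lemma}
\begin{proof}
Since $\theta v\in X^*$, the automorphism $\sigma_v$ commutes with $\hat g$.
By \eqref{Eq:comm}, it is implemented on $M(1)[g^s]\otimes T_s$ by $e_{\pm(1-g^s)v}$.
Hence $\sigma_v$ fixes every member of $J_X$, and it lifts.
By Schur's lemma, each lift acts on $T_s$ as a multiple of $e_{\pm(1-g^s)v}$.
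This gives the irreducibility and the last assertion.
The radical of the form $(v|\theta v')\bmod\Z$ on $\theta^{-1}X$ is $X^*$, so $Q_X$ is extraspecial.
\end{proof}

\begin{lemma}\label{L:cent}
Let $h\in O_g(X)$, and let $Y$ be a subgroup with $X^*\subset Y\subset\theta^{-1}X$ and $(1-h)Y\subset X^*$.
Then every lift $\tilde h$ of $\hat h$ centralizes the preimage of $Y/X^*$ in $Q_X$.
\end{lemma}
\begin{proof}
Taking commutators with $\tilde h$ defines a homomorphism $Y/X^*\to Z$.
A lift of $\vartheta$ centralizes $Z$ and commutes with $\tilde h$ modulo $Z$, so this homomorphism is invariant under $-1$.
As $p$ is odd, it is trivial.
\end{proof}

\section{Lattices associated with generalized Reed--Muller codes}
In Sections 4--7, $(p,d)$ is one of $(3,3)$, $(5,1)$ and $(7,1)$, and $\Omega=\F_p^d$.

\subsection{Construction of the lattices}\label{S:lat}
If $p=3,7$, set $I=\{1\}$ and $u=(1)$.
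If $p=5$, set $I=\{1,2\}$, $u=(1,2)$ and $u'=(0,1)$.
Let $R=\OO^{\Omega\times I}=\OO^\Omega\otimes_\OO\OO^I$ be the orthogonal sum of copies of $\OO$.
It is a root lattice of type $A_2^{27}$, $A_4^{10}$ or $A_6^7$. Its rank is $c=54,40,42$, and $\varepsilon=3,2,2$, respectively.

View the coordinates $x_1,\dots,x_d$ on $\Omega$ as functions with values in $\{0,\dots,p-1\}$.
For $\alpha\in\{0,\dots,p-1\}^d$, set $\binom x\alpha=\prod_i\binom{x_i}{\alpha_i}$ and $|\alpha|=\sum_i\alpha_i$.
The following vectors form an $\OO$-basis $\mathcal B$ of $R$:
\[
\tbinom x\alpha\otimes u\ \text{ of degree }|\alpha|,\qquad\text{and, if $p=5$,}\qquad \tbinom x\alpha\otimes u'\ \text{ of degree }|\alpha|+2 .
\]
The degrees range from $0$ to $6$.
There is one vector $b_0=1\otimes u$ of degree $0$, and one vector $\delta$ of degree $6$.

Let $C_a\subset R/\theta R=\F_p^{\Omega\times I}$ be the code spanned by the basis vectors of degree at most $a$.
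If $p=3,7$, it is the generalized Reed--Muller code $RM(a)$ of polynomial functions of degree at most $a$.
If $p=5$, it consists of the pairs $(f,2f+f')$ with $f\in RM(a)$ and $f'\in RM(a-2)$.
The minimum weights in Table \ref{T:codes} follow from those of the codes $RM(a)$ (\cite{DGM}).

\begin{table}[ht]
\caption{The basis $\mathcal B$ and the codes $C_a$, $a=0,\dots,6$}\label{T:codes}
\begin{tabular}{|c|c|c|}
\hline
$p$&basis vectors of degree $a$&minimum weight of $C_a$\\ \hline\hline
$3$&$1,3,6,7,6,3,1$&$27,18,9,6,3,2,1$\\ \hline
$5$&$1,1,2,2,2,1,1$&$10,8,5,4,2,2,1$\\ \hline
$7$&$1,1,1,1,1,1,1$&$7,6,5,4,3,2,1$\\ \hline
\end{tabular}
\end{table}

For integers $k_0,\dots,k_6$ with $k_{a+1}-k_a\in\{0,1\}$, set
\[
[k_0,\dots,k_6]=\bigoplus_{b\in\mathcal B}\theta^{k_{\deg b}}\OO b .
\]

\begin{lemma}\label{L:dual}
The dual lattice of $[k_0,\dots,k_6]$ is $[-1-k_6,\dots,-1-k_0]$.
\end{lemma}
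\begin{proof}
Let $\langle\ ,\ \rangle$ be the standard Hermitian form on $\Q(\zeta)^{\Omega\times I}$.
Two $\OO$-lattices pair integrally if and only if their Hermitian products lie in $\theta^{-1}\OO$.
The sum over $\F_p$ of a polynomial of degree less than $p-1$ vanishes, and $p\OO=\theta^{p-1}\OO$.
For $p=5$ we also have $\langle u,u\rangle=5$.
It follows that, for $b,b'\in\mathcal B$ of degrees $a,a'$,
\[
\langle b,b'\rangle\in\theta^{m}\OO,\qquad m=\max\{0,6-a-a'\} .
\]
Since $k_{6-a'}-k_a\le m$, the two lattices in the statement pair integrally.
The lemma holds for $R=[0,\dots,0]$, and there are as many basis vectors of degree $a$ as of degree $6-a$.
Comparing volumes, we obtain equality.
\end{proof}

We use the following four lattices:
\begin{align*}
N&=[-1,-1,-1,0,0,0,0],& N^*&=[-1,-1,-1,-1,0,0,0],\\
N_0&=[-1,-1,-1,0,0,0,1],& N_0^*&=[-2,-1,-1,-1,0,0,0],\\
N_1&=[-2,-1,-1,0,0,0,1],& N_1^*&=[-2,-1,-1,-1,0,0,1],\\
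L&=[-2,-1,-1,0,0,1,1],& L^*&=[-2,-2,-1,-1,0,0,1].
\end{align*}
They are integral, hence even, and they satisfy \eqref{Eq:as}.
In the terminology of \cite{LS}, $N$ is obtained from $C_2$ by Construction A, and $N_0$ plays the role of Construction B.
We have $N_0=N\cap N_1$, $L\subset N_1\subset L^*$ and $\delta\in\theta^{-1}L\setminus L^*$. Moreover,
\begin{equation}\label{Eq:gens}
\begin{aligned}
N_1&=N_0+\Z\chi b_0,& N_0^*&=N^*+\Z\chi b_0=N_1^*+\Z\delta,\\
L^*&=N_1^*+\textstyle\sum_{i}\Z\chi x_i\otimes u .&&
\end{aligned}
\end{equation}

A vector $v\in\theta^jR\setminus\theta^{j+1}R$ is said to have \emph{level} $j$. Its \emph{leading word} is the image of $\theta^{-j}v$ in $R/\theta R$.
At level $j$, the leading words of $L$ lie in $C_{2j+4}$, and those of $L^*$ lie in $C_{2j+5}$.

\subsection{Isometries}
Let $E\cong p^{1+2d}$ be the group of isometries of $R$ generated by the translations of $\Omega$ and the multiplications by $\zeta^{x_1},\dots,\zeta^{x_d}$.
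Its center is $\langle g\rangle$.
Let $\iota$ be the isometry induced by the map $x\mapsto-x$ on $\Omega$. It inverts $E/\langle g\rangle$.

\begin{proposition}\label{P:iso}
The groups $E$ and $\langle\iota\rangle$ preserve $N$, $N_0$, $N_1$ and $L$.
Let $\GG$ be the normalizer of $E$ in $O_g(L)$.
\begin{enumerate}[{\rm (1)}]
\item $\GG/E\cong Sp_{2d}(p)\times G_0$, where $G_0=\{\pm1\}$ if $p=3,7$ and $G_0=SL_2(5)$ if $p=5$.
\item $L/\theta L^*$ and $L^*/L$ are irreducible $\GG$-modules on which $E$ acts trivially. The group $E$ acts non-trivially on $L/\theta L$.
\item The kernel of $\GG/E$ on $L/\theta L^*$ is generated by $\iota$. Moreover, $\iota$ acts as $-1$ on $N^*/N$ and on $L^*/N_1^*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\RR\subset\OO^\Omega$ be the $\OO$-span of the functions $\zeta^q$, $q\in RM(2)$. It is a ring. We claim that
\begin{equation}\label{Eq:R}
\RR=\bigoplus_\alpha\theta^{\lceil|\alpha|/2\rceil}\OO\tbinom x\alpha .
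\end{equation}
Lift $q$ to a polynomial with non-negative integral coefficients. Then $\zeta^q=\sum_j(-\theta)^j\binom qj$.
The integer-valued polynomial $\binom qj$ is an integral combination of the $\binom x\alpha$ with $|\alpha|\le2j$, which gives one inclusion.
Conversely,
\[
\prod_{i=1}^j(1-\zeta^{q_i})\equiv\theta^jq_1\cdots q_j\pmod{\theta^{j+1}},
\]
and the products $q_1\cdots q_j$ span $RM(2j)$.
Thus both sides of \eqref{Eq:R} have the same leading words at each level.
Since $\RR\supset p^d\OO^\Omega$ by Fourier inversion, the claim follows.

The lattice $\RR$ is preserved by the affine maps of $\Omega$ and by the multiplications by the $\zeta^q$.
Set $\gamma=\sum_{y\in\F_p}\zeta^{y^2}$, and consider the partial Fourier transform
\[
f\longmapsto\gamma^{-1}\sum_{y\in\F_p}\zeta^{x_1y}f(y,x_2,\dots,x_d).
\]
It sends $\zeta^q$ to $\pm\zeta^{q'}$ or to $\pm\gamma1_{\{\ell=0\}}\zeta^{q'}$, where $q'\in RM(2)$ and $\ell\in RM(1)$.
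Since $\gamma1_{\{\ell=0\}}=\gamma-\sum_a\left(\frac ap\right)\zeta^{a\ell^2}$, it also preserves $\RR$.
These isometries normalize $E$ and induce $Sp_{2d}(p)$ on $E/\langle g\rangle$; they give the Weil representation.

By \eqref{Eq:R}, $L=\theta^{-2}\RR\otimes_\OO Y$, where $Y=\OO$ if $p=3,7$ and $Y=\OO u+\theta\OO u'$ if $p=5$.
Hence the above isometries lie in $\GG$, and the centralizer of $E$ in $\GG$ is $O_g(Y)$.
If $p=3,7$, this is $\{\pm1\}\times\langle g\rangle$.
If $p=5$, then $\theta^{-1}Y$ is even unimodular of rank $8$, and $O_g(Y)=SL_2(5)\times\langle g\rangle$ (\cite{Sp}).
The Schur multiplier of $Sp_{2d}(p)$ is trivial in our three cases, so (1) follows.

The two constituents of the Weil representation, of degrees $(p^d\pm1)/2$, remain absolutely irreducible modulo $p$ (\cite{ZS}).
For $p=5$, $Y/\theta Y$ is the natural module of $SL_2(5)$.
Hence $L/\theta L$ has exactly two composition factors. They must be $L/\theta L^*$ and $\theta L^*/\theta L\cong L^*/L$.
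The normal $p$-subgroup $E$ acts trivially on both.
The vector $(1-\zeta^{x_1})\chi b_0$ has level $-1$ and its leading word is not in $C_0$, so it is not in $\theta L$. This proves (2).

Both $E$ and $\iota$ preserve $R$ and $C_2$, hence $N$.
By (2), $E$ preserves $N_1$, hence $N_0$.
As $\iota$ fixes $b_0$, it preserves $N_0$ and $N_1$ by \eqref{Eq:gens}.
It acts as $-1$ on $N^*/N\cong C_3/C_2$ and on $L^*/N_1^*\cong C_1/C_0$.
Finally, both direct factors in (1) act non-trivially on $L/\theta L^*$, so the kernel lies in the center $\langle-1,\iota\rangle$ of $\GG/E$.
On this module $\iota$ acts as a scalar, and it fixes $\chi b_0\notin\theta L^*$. This proves (3).
\end{proof}

Write $|L/\theta L^*|=p^{2r}$. By Table \ref{T:codes}, $r=7,3,2$ for $p=3,5,7$.

\subsection{Short vectors}

\begin{lemma}\label{L:min}
The minimum norm of $L^*$ is greater than $2$.
The minimum norm of $L$ is $2\varepsilon$, and $L$ has at most $181440$, $3600$ and $2352$ minimal vectors for $p=3$, $5$ and $7$, respectively.
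\end{lemma}
\begin{proof}
By Lemma \ref{L:short}, a vector of level $j\in\{-2,-1,0\}$ with leading word $w$ has norm at least $\mu_j\,\mathrm{wt}(w)$. A vector of positive level has norm at least $2\varepsilon$.
Table \ref{T:codes} now shows that the non-zero vectors of $L^*$ have norm at least $16/5$, and that those of $L$ have norm at least $2\varepsilon$. The value $2\varepsilon$ is attained in $\theta R\subset L$.

Let $v,v'$ be minimal vectors of $L$ with the same level $j\le0$ and the same leading word $w$.
Then $\mu_j\,\mathrm{wt}(w)=2\varepsilon$, and both vectors vanish outside the support of $w$.
By Lemma \ref{L:short}, $v'=\zeta^fv$ for an $\F_p$-valued function $f$ on this support.
Since $v-v'\in L$, we have $fw\in C_{2j+6}$.
So the number of minimal vectors with leading word $w$ is at most the number of words of $C_{2j+6}$ supported in the support of $w$.

For $j=-2$, the word $w$ is one of the $p-1$ non-zero words of $C_0$.
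Let $j=-1$ or $0$.
If $p=7$, there is no word of the required weight.
If $p=3$, then $\pm w$ is the characteristic function of one of the $39$ affine planes or of one of the $117$ affine lines, respectively (\cite{DGM}).
If $p=5$ and $j=-1$, then $w$ is constant on one of the two sets $\Omega\times\{i\}$ and zero on the other, and Lemma \ref{L:short} allows two values of the constant.
If $p=5$ and $j=0$, then $w$ is a multiple of $u$ placed at one point of $\Omega$.
We obtain the following upper bounds, where the column $j\ge1$ comes from Lemma \ref{L:short} (2).
\[
\begin{array}{c|cccc|c}
p&j=-2&j=-1&j=0&j\ge1&\text{total}\\ \hline
3&2\cdot3^{10}&78\cdot3^6&234\cdot3^3&27\cdot6&181440\\
5&4\cdot5^4&4\cdot5^3&20\cdot5^2&10\cdot10&3600\\
7&6\cdot7^3&0&0&7\cdot42&2352
\end{array}
\]
This proves the lemma.
\end{proof}

\section{The VOA $U$ and the centralizer of $z$}
Choose a lift of $-g$ on $V_N$. Restrict it to $V_{N_0}$, extend it to $V_{N_1}$, and restrict it to $V_L$.
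This fixes compatible lifts $\hat h$ on the four lattice VOAs.
We identify $E$ with its lift.

Let $\tilde E$ and $\tilde\GG$ be the groups of all lifts to $\tilde V_L$ of the automorphisms $\hat h$ with $h\in E$ and $h\in\GG$, respectively.
Then $\tilde E/Z\cong E/\langle g\rangle$.
Let $\tilde\iota$ be the unique lift of $\hat\iota$ of order $2$.
Set $Q=Q_L\cong p^{1+2r}$ and $\bar E=[\tilde E,\tilde\iota]$.

\begin{lemma}\label{L:Ebar}
The group $\tilde E$ is abelian, and $\tilde E=Z\times\bar E$.
Both $\tilde E$ and $\tilde\iota$ centralize $Q$.
For each $s\ne0$, the kernel of $\tilde E$ on $T_s$ is $\bar E$.
\end{lemma}
\begin{proof}
By Proposition \ref{P:iso} and Lemma \ref{L:cent}, $\tilde E$ and $\tilde\iota$ centralize $Q$.
Hence $\tilde E$ acts on $T_s$ by scalars, and both $[\tilde E,\tilde E]$ and $\bar E$ act trivially on $T_s$.
Since $[\tilde E,\tilde E]\subset Z$ and $Z$ is faithful on $T_s$, the group $\tilde E$ is abelian.
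Since $\tilde\iota$ centralizes $Z$ and inverts $\tilde E/Z$, we have $\tilde E=Z\times\bar E$.
\end{proof}

\begin{definition}
Set $U=(\tilde V_L)^{\bar E}$ and $\Gamma=\Aut(U)$.
\end{definition}

The VOA $U$ is a strongly rational twisted extension of $V_L^E$, and it contains every $T_s$.
By Lemma \ref{L:Ebar}, the group $Q\tilde\GG$ normalizes $\bar E$.
Hence $\CC=Q\tilde\GG/\bar E$ is a subgroup of $\Gamma$. It has $Q$ as a normal subgroup, with $\CC/Q\cong\GG/E$.
We write $\iota$ also for the image of $\tilde\iota$ in $\CC$.

\begin{proposition}\label{P:cent}
We have $C_\Gamma(z)=\CC$ and $C_\Gamma(Q)=Z\times\langle\iota\rangle$.
\end{proposition}
\begin{proof}
We first find the irreducible $V_L^E$-modules of conformal weight $1$.
A non-central element $h\in E$ has each $p$-th root of unity as an eigenvalue on $\h$ with multiplicity $c/p$.
By \cite{DL}, the weights of the $h$-twisted $V_L$-modules are at least
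\[
\frac cp\cdot\frac1{4p^2}\sum_{k=1}^{p-1}k(p-k)=\frac{p-1}p\,\varepsilon>1 .
\]
The weights of the $\hat g^s$-twisted modules, $s\neq0$, are at least $\varepsilon$.
By Lemma \ref{L:min}, the weights of $V_{\lambda+L}$ exceed $1$ for $\lambda\in L^*\setminus L$.
By (A), the irreducible $V_L^E$-modules of conformal weight $1$ are therefore the submodules of $V_L$ which correspond to the constituents of the $E$-module $\h$.
As $\h$ is faithful, the constituents of their iterated fusion products are exactly the irreducible $V_L^E$-submodules of $V_L$.
By (B), every automorphism of $V_L^E$ extends to an automorphism of $V_L$ normalizing $E$.

Now let $y\in C_\Gamma(z)$, and let $y'\in\Aut(V_L)$ extend its restriction to $U^0=V_L^E$.
Since $y$ fixes the isomorphism class of $U^1$, which occurs in a $\hat g$-twisted module, $y'$ centralizes $\hat g$ by (A).
As $L$ is rootless, $y'=\sigma_v\hat h$ with $h\in\GG$ and $v\in\h$.
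Then $\sigma_v$ normalizes $E$, and so it centralizes $E$. This means that $(1-k)v\in L^*$ for all $k\in E$.

The vectors $v$ with this property form a $\GG$-module between $\theta^{-1}L$ and $\theta^{-1}L^*$.
It is not $\theta^{-1}L^*$, since otherwise $E$ would act trivially on the dual module $L/\theta L$ of $\theta^{-1}L^*/L^*$.
By Proposition \ref{P:iso} (2), it is $\theta^{-1}L$.
Thus $y$ agrees with an element of $\CC$ on $U^0$, and $y\in\CC Z=\CC$.

The second assertion follows from the first, Proposition \ref{P:iso} (3) and Lemma \ref{L:Ebar}.
\end{proof}

\section{Extra automorphisms of $U$}
Set $W_0=V_{N_0}^{\hat g}$ and $W=\tilde V_{N_1}$.
We transport an inner automorphism of $V_N$ along the chain
\[
V_N\ \supset\ W_0\ \subset\ W\ \supset\ U .
\]
The last inclusion is established in Section \ref{S:second}.

\subsection{A triality automorphism of $V_N$}
The construction in this subsection is that of \cite[Section 6.2]{LS}, normalized so as to be compatible with the translations.

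For $(x,i)\in\Omega\times I$, let $\g_{x,i}\subset(V_N)_1$ be the simple Lie algebra of type $A_{p-1}$ attached to the corresponding summand of $R$.
Define $F,G\in SL_p(\C)$ on a basis $(v_k)_{k\in\F_p}$ by $Fv_k=\zeta^kv_k$ and $Gv_k=v_{k+1}$.
Identify $\g_{0,i}$ with $\mathfrak{sl}_p(\C)$ in such a way that $G$ induces $g$ on the diagonal matrices and $F$ acts as $\sigma_{\pm\chi}$, with a sign independent of $i$.
All lifts of $-g$ are conjugate under the torus. So we may assume that $\xi$ acts on $\g_{0,i}$ as $A\mapsto-GA^tG^{-1}$.
Use the lifts of the translations to identify each $\g_{x,i}$ with $\g_{0,i}$.

Then $SL_p(\C)^{\Omega\times I}$ acts on $V_N$, and the lifts of the translations permute its factors.
So does $\hat\iota$: it acts on $\g_{0,i}$ as an element of the torus commuting with $\xi$, hence trivially.
For an integer-valued function $a$ on $\Omega$, set
\[
F^a=(F^{u_ia(x)})_{x,i},\qquad G^a=(G^{a(x)})_{x,i}.
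\]
Then $F^a=\sigma_{\pm\chi a\otimes u}$.
Since $G$ is an orthogonal matrix, $G^a$ commutes with $\xi$. Hence $G^a$ is our lift of the multiplication by $\zeta^a$.

Let $S_i=\kappa_i\,p^{-1/2}(\zeta^{u_ijk})_{j,k\in\F_p}$, where the fourth root of unity $\kappa_i$ is chosen so that $\det S_i=1$.
Let $\tau=(S_i)_{x,i}\in\Aut(V_N)$.
It commutes with $\hat\iota$ and with the lifts of the translations, and
\begin{equation}\label{Eq:tau}
\tau^4=1,\qquad \tau G^a\tau^{-1}=F^a,\qquad \tau F^a\tau^{-1}=G^{-a}.
\end{equation}
Write $F^{\mathbf 1}$ and $G^{\mathbf 1}=\hat g$ for the elements given by the constant function $1$.
By \eqref{Eq:gens}, they generate a group $\Z_p^2$ of automorphisms of $V_N$. The fixed-point subVOA of $F^{\mathbf 1}$ is $V_{N_0}$, and that of the whole group is $W_0$.
Hence $\tau$ restricts to an automorphism of $W_0$.

\subsection{Lifting $\tau$ to $W$}
Let $z'\in Q_{N_1}$ be a lift of $\sigma_\delta$, and set $A=\langle z,z'\rangle\subset\Aut(W)$.
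By \eqref{Eq:gens}, $A$ has order $p^2$ and $W^A=W_0$.
Thus $W$ and $V_N$ are the extensions of $W_0$ associated with totally isotropic planes $J$ and $J_0$ in $\irr(W_0)$, and $A\cong\Z_p^2$ is the character group of $J$.

Let $\tilde\iota$ also denote the lift of $\hat\iota$ to $W$ of order $2$.
It centralizes $Z$. It centralizes $A/Z$ as well, since $\iota$ acts trivially on $N_1/N_0$.
Hence it centralizes $A$.

\begin{proposition}\label{P:lift}
The automorphism $\tau$ of $W_0$ lifts to an automorphism $\tilde\tau$ of $W$. This lift normalizes $A$, centralizes $\tilde\iota$ and does not normalize $Z$.
\end{proposition}
\begin{proof}
Let $D$ be the fixed subspace of $\hat\iota$ in $\irr(W_0)$.
It is non-degenerate and $\tau$-invariant, and it contains $J$ and $J_0$.
The involution $\hat\iota$ acts as $-1$ on $J_0^\perp/J_0=\mathcal D(N)$, so $\dim D=4$.
A common member of $J$ and $J_0$ has type $0$ and occurs both in $V_{N_1}^{\hat g}$ and in $V_N$.
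Since $N\cap N_1=N_0$, it is $W_0$. Therefore $D=J_0\oplus J$.

The totally isotropic complements of $J_0$ in $D$ form an affine line over $\F_p$ with translation group $\bigwedge^2J_0$.
By \eqref{Eq:tau}, $\tau$ has determinant $1$ on $J_0$. Hence it acts on this line by a translation.
Since $\tau^4=1$ and $p$ is odd, the translation is trivial.
Thus $\tau$ preserves $J$, and it has a lift $\tilde\tau$ normalizing $A$.
The coset $\tilde\iota A$ is preserved by $\tilde\tau$ and contains only one involution, so $\tilde\tau$ centralizes $\tilde\iota$.

The line of $J$ on which $z$ is trivial consists of the members of type $0$. It is $J\cap V_{N_0}(1)^\perp$, where $V_{N_0}(1)\in J_0$.
By \eqref{Eq:tau}, $\tau$ does not preserve the subVOA $V_{N_0}$ of $V_N$, so it moves the line $\langle V_{N_0}(1)\rangle$.
As $J$ and $J_0$ are dual to each other, $\tilde\tau$ does not normalize $Z$.
\end{proof}

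\subsection{A second description of $U$}\label{S:second}
Let $B$ be the preimage of $L^*/N_1^*$ in $Q_{N_1}$.
Let $\tilde E_1$ be the group of all lifts to $W$ of the elements of $E$.
Set $H=[B\tilde E_1,\tilde\iota]$.

\begin{lemma}\label{L:H}
The group $B\tilde E_1$ is abelian and equal to $Z\times H$.
Moreover, $W^H\cong U$ as extensions of $V_L^E$.
\end{lemma}
\begin{proof}
Since $\theta L^*\subset L$, the group $B$ is abelian by Lemma \ref{L:Q}.
By Proposition \ref{P:iso} (3), $B=Z\times B^-$ with $B^-=[B,\tilde\iota]$.
The simple VOA $W^{B^-}$ is a $\Z_p$-graded extension of $W^B=V_L^{\hat g}$ with one component of each type.
A lift of $\vartheta$ commutes with $\tilde\iota$ modulo $Z$, so it preserves $W^{B^-}$.
Hence $\vartheta$ fixes the isomorphism class of each component, and the components are the members of $J_L$.
By (C), we may identify $W^{B^-}$ with $\tilde V_L$.

By Proposition \ref{P:iso} (2) and Lemma \ref{L:cent}, $\tilde E_1$ centralizes $B$.
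Restriction to $W^{B^-}$ is then an isomorphism from $\tilde E_1$ to $\tilde E$, compatible with $\tilde\iota$.
By Lemma \ref{L:Ebar}, $\tilde E_1$ is abelian and $[\tilde E_1,\tilde\iota]$ corresponds to $\bar E$.
Hence $H=B^-\times[\tilde E_1,\tilde\iota]$, and $W^H=(\tilde V_L)^{\bar E}=U$.
\end{proof}

\begin{theorem}\label{T:extra}
There is a subgroup $A\cong\Z_p^2$ with $Z\subset A\subset Q$ all of whose subgroups of order $p$ are conjugate in $C_\Gamma(\iota)$.
In particular, $U$ has extra automorphisms.
\end{theorem}
\begin{proof}
We use the group $A\subset\Aut(W)$ defined above.
The group $B\tilde E_1$ preserves $W_0$, so it normalizes $A$.
Since $\tilde\iota$ centralizes $A$, so does $H$.
As $\tilde\iota$ inverts $H$, we obtain
\[
AH=A\times H\qquad\text{and}\qquad H=[AH,\tilde\iota].
\]
By \eqref{Eq:gens}, $AH$ is the group of all lifts to $W$ of the subgroup of $\Aut(W_0)$ generated by the $F^{x_i}$, the $G^{x_i}$ and the lifts of the translations.
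This subgroup is normalized by $\tau$, by \eqref{Eq:tau}.
Hence $\tilde\tau$ normalizes $AH$.
It centralizes $\tilde\iota$, so it normalizes $H$ and acts on $W^H=U$.

The group $A$ acts faithfully on $U$, and $z'$ acts on $U^0$ as $\sigma_\delta$.
Since $\delta\in\theta^{-1}L\setminus L^*$, we have $z'\in Q\setminus Z$.
Hence $Q$ permutes transitively the $p$ subgroups of order $p$ of $A$ other than $Z$.
By Proposition \ref{P:lift}, $\tilde\tau$ conjugates $Z$ to one of them.
Both $Q$ and $\tilde\tau$ centralize $\iota$.
\end{proof}

\section{The automorphism group of $U$}

\subsection{Identification of the group}
For standard properties of the finite simple groups, we refer to \cite{GLS,ATLAS}.

\begin{theorem}\label{T:group}
The group $\Gamma$ is isomorphic to $2\times F_4(3)$, $\Spin_7(5)$ and $2\times G_2(7)$ for $p=3$, $5$ and $7$, respectively. Its center is $\langle\iota\rangle$, and $z$ is a long root element.
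\end{theorem}
\begin{proof}
\emph{Step 1: $\Gamma$ is finite.}
The VOA $U$ is finitely generated, so $\Gamma$ is a linear algebraic group (\cite{DG}).
Since $A$ is abelian and not cyclic, the Lie algebra of $\Gamma$ is spanned by the fixed subspaces of the elements $a\in A\setminus\{1\}$.
These subspaces are the Lie algebras of the groups $C_\Gamma(a)$, which are finite by Theorem \ref{T:extra} and Proposition \ref{P:cent}.

\emph{Step 2: reduction to a simple group.}
Let $P$ be a Sylow $p$-subgroup of $\CC$.
By Proposition \ref{P:cent}, its center is $Z$, so $P$ is a Sylow $p$-subgroup of $\Gamma$.
Its order is $3^{24}$, $5^9$ and $7^6$, respectively.

Let $O=O_{p'}(\Gamma)$.
The group $O_{p'}(\CC)$ centralizes $Q$, so it is $\langle\iota\rangle$.
By Theorem \ref{T:extra}, $C_O(a)\subset\langle\iota\rangle$ for all $a\in A\setminus\{1\}$.
These centralizers generate $O$ by coprime action. Hence $O\subset\langle\iota\rangle$.

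Set $\bar\Gamma=\Gamma/O$, and let $\Sigma$ be a minimal normal subgroup of $\bar\Gamma$.
Its order is divisible by $p$, so it contains the center $Z$ of $P$. In particular, $\Sigma$ is unique.
It contains $A$ by Theorem \ref{T:extra}, and hence it contains $Q$, because $\CC$ is irreducible on $Q/Z$.
Thus $\Sigma$ is non-abelian, and the center of $P\cap\Sigma$ is the cyclic group $Z$.
Therefore $\Sigma$ is simple and $\bar\Gamma\subset\Aut(\Sigma)$.

Since $\mathrm{Out}(\Sigma)$ is solvable, $\Sigma$ contains the image of the last term of the derived series of $\CC$.
Hence $P\subset\Sigma$, and the non-abelian composition factors of $C_\Sigma(z)$ are
\[
PSp_6(3)\ \ (p=3),\qquad PSL_2(5)\text{ twice}\ \ (p=5),\qquad PSL_2(7)\ \ (p=7).
\]
Moreover, $C_\Sigma(z)$ has no components, since a component would centralize $Q$.

\emph{Step 3: identification of $\Sigma$.}
If a Sylow $p$-subgroup of an alternating group has cyclic center, then its order is $p^{1+p+\dots+p^k}$ for some $k$. So $\Sigma$ is not alternating.
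No sporadic group has order divisible by $3^{24}$, and only the Monster has order divisible by $5^9$ or $7^6$.
In the Monster, the relevant centralizers are $5^{1+6}{:}2.J_2$ and $7^{1+4}{:}2.A_7$. So $\Sigma$ is not sporadic.
In a group of Lie type, a non-solvable centralizer of a semisimple element of prime order has a component (\cite[Theorem 4.2.2]{GLS}).
Hence $\Sigma$ is of Lie type in characteristic $p$.

Since the center of $P$ has order $p$, the field of definition is $\F_p$ and $Z$ is a long root subgroup.
The order of $P$ leaves the candidates
\[
F_4(3);\qquad\Omega_7(5),\ PSp_6(5);\qquad G_2(7),\ PSL_4(7),\ PSU_4(7).
\]
In $PSp_6(5)$, the centralizer of $z$ involves $PSp_4(5)$.
In $PSL_4(7)$ and $PSU_4(7)$, the group $SL_2(7)$ is reducible on $Q/Z$, contrary to Proposition \ref{P:iso}.
Thus $\Sigma$ is $F_4(3)$, $\Omega_7(5)$ or $G_2(7)$.

\emph{Step 4: conclusion.}
For $p=3,7$, we have $\mathrm{Out}(\Sigma)=1$, so $\bar\Gamma=\Sigma$.
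For $p=5$, the group $\CC$ is perfect, so its image lies in $\Sigma$. The long root elements form a single conjugacy class of $\Sigma$, so $\bar\Gamma=\Sigma$ by the Frattini argument.
By the Borel--Tits theorem, $O_{p'}(C_\Sigma(z))=1$, whence $O=\langle\iota\rangle$.
The Schur multipliers of $F_4(3)$ and $G_2(7)$ are trivial, so $\Gamma\cong2\times\Sigma$ for $p=3,7$.
For $p=5$, we have $\iota\in[\CC,\CC]$, so $\Gamma$ is the double cover $\Spin_7(5)$ of $\Sigma$.
\end{proof}

\subsection{The lowest primary space and the fusion group}

\begin{proof}[Proof of Main Theorem 1]
Part (i) is Theorem \ref{T:group}.

(ii) By Lemma \ref{L:min}, $U$ agrees with the Heisenberg orbifold $M(1)^E$ in weights less than $\varepsilon$.
Each eigenspace $\h_{\zeta^s}$ of $g$, $s\ne0$, is a sum of $|I|$ copies of an irreducible $E$-module.
Hence $M(1)^E_1=0$ and $\dim M(1)^E_2=|I|^2(p-1)/2$, which is $1$, $8$ and $3$ for $p=3$, $5$ and $7$. This proves the first assertion.

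Let $p=3$. The space $(\h\otimes\h)^E$ has dimension $2$.
The space $\h_\zeta$ has a basis $(h_x)_{x\in\Omega}$, and $S^3(\h_\zeta)^E$ is spanned by the sums over the translation orbits of the monomials $h_xh_{x'}h_{x''}$ with $x+x'+x''=0$.
There are $1+13$ such orbits.
Thus $\dim M(1)^E_3=2+2\cdot14=30$.

Now let $p$ be any of the three primes.
The stabilizer in $E$ of a non-zero vector of $L$ meets $\langle g\rangle$ trivially, so its orbit has at least $p^{d+1}$ elements.
By Lemma \ref{L:min}, the minimal vectors contribute at most $2240$, $144$ and $48$ to $\dim U_\varepsilon$.
The spaces $T_s$ contribute $(p-1)p^r=4374$, $500$ and $294$.
The Virasoro subVOA has dimension $1$ in weight $\varepsilon$. Therefore
\[
\dim P_\varepsilon\le 6643,\quad 651,\quad 344,
\]
respectively.
These numbers are the least degrees of non-trivial complex representations of $F_4(3)$, $\Spin_7(5)$ and $G_2(7)$ (\cite{Lu1,TZ}).
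The element $z\in[\Gamma,\Gamma]$ acts non-trivially on $T_1\subset P_\varepsilon$.
Hence equality holds and $P_\varepsilon$ is irreducible.

(iii) The irreducible $V_L^E$-modules other than $V_L^E$ have positive conformal weight, and hence the same holds for $U$.
By \cite{DJX,DRX}, the quantum dimensions of the irreducible $U$-modules are at least $1$, and the sum of their squares is
\[
|\mathcal D(L)|\,|E|^2/p^2=3^{25},\quad5^8,\quad7^7 .
\]
The simple currents of order dividing $p$ form an $\F_p\Gamma$-module $\mathcal M$.
The eigenspaces of $\bar E$ in $\tilde V_L$ give a subspace of $\mathcal M$ dual to $E/\langle g\rangle$. On this subspace $Sp_{2d}(p)$ acts naturally and $\iota$ acts as $-1$.
Hence $\mathcal M$ has a composition factor on which $\Gamma$ is faithful.
By \cite{Lu2}, its dimension is at least $25$, $8$ and $7$, respectively.
Comparing with the sum above, we see that $\mathcal M$ is irreducible of this dimension and that $\irr(U)=\mathcal M$.
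\end{proof}

\begin{remark}
Theorem \ref{T:extra} can be checked against the counts in Lemma \ref{L:min}, which are now known to be exact.
The element $z'$ has trace $0$ on each $T_s$. It acts on $e^\alpha$ by a non-trivial scalar exactly when $\alpha$ has level $-2$.
Its traces on $P_\varepsilon$ are therefore $29+782-729=82$, $\ 7+44-25=26$ and $2+6-7=1$.
The traces of $z$ are $2269-2187=82$, $\ 151-125=26$ and $50-49=1$.
\end{remark}

\begin{proof}[Proof of Main Corollary 1]
Let $U^-$ be the $(-1)$-eigenspace of $\iota$ in $U$.
Since $\iota$ acts as $-1$ on $\irr(U)$, the only $\iota$-stable irreducible $U$-module is $U$.
The other irreducible $U$-modules remain irreducible over $U^\iota$ and are fixed by fusion with $U^-$. So they are not simple currents.

There is exactly one irreducible $\iota$-twisted $U$-module (\cite{DLM}), and it gives two irreducible $U^\iota$-modules.
If one of them were a simple current, then fusion with it would give a bijection between the irreducible $U^\iota$-modules of untwisted type and those of twisted type. This is impossible, as there are more than two of the former.

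Thus $U^-$ is the only non-trivial simple current of $U^\iota$.
By (B), every automorphism of $U^\iota$ extends to $U$, and $\Aut(U^\iota)\cong\Gamma/\langle\iota\rangle$.
\end{proof}

\section{An upper bound for the rank}
In this section, $p$ is any odd prime, and $U$ is any twisted extension of $V_L^K$ as in the Introduction.
Let $(h_i)$ and $(\bar h_i)$ be dual bases of the eigenspaces $\h_\zeta$ and $\h_{\zeta^{-1}}$ of $g$.
Since $K$ centralizes $\hat g$, the vectors
\[
w_{k,l}=\sum_ih_i(-k)\bar h_i(-l)\vac\qquad(k,l\ge1)
\]
belong to $U^0=V_L^K$.

\begin{proposition}\label{P:detect}
Let $y\in\Aut(U)$.
Suppose that $y$ fixes $w_{2,1}$ if $p=3$, and that $y$ fixes $w_{1,1}$ if $p\ge5$.
Then $y$ preserves $U^0$.
\end{proposition}
\begin{proof}
Let $p=3$. Then $w_{1,1}$ is the conformal vector, and the Heisenberg relations give
\begin{align*}
L(-1)w_{k,l}&=k\,w_{k+1,l}+l\,w_{k,l+1},\\
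(w_{2,1})_{(1)}w_{k,l}&=k^2w_{k+1,l}-l(l+1)\,w_{k,l+1}.
\end{align*}
By induction, $y$ fixes every $w_{k,l}$.
For $v\in U^s$ and $\lambda$ in the graded dual of $U^s$, consider the Laurent series
\[
\Phi_{\lambda,v}=\frac c2\,\lambda(v)(x-1)^{-2}+\sum_{k\ge1}\lambda\big(Y(w_{k,1},1)v\big)(x-1)^{k-1}.
\]
Extend $\lambda$ to the $\hat g^s$-twisted $V_L$-module containing $U^s$.
By associativity, $\Phi_{\lambda,v}$ is the expansion at $x=1$ of $\sum_i\lambda(Y(h_i,x)Y(\bar h_i,1)v)$.
This function lies in $x^{-s/3}\C(x)$, for a suitable convention on twisted modules.

Suppose that $y$ has a non-zero component $\phi:U^s\to U^{s'}$.
Choose $v$ and $\lambda$ with $\lambda(\phi v)\ne0$.
Since $\phi$ commutes with the modes of all $w_{k,1}$, we have $\Phi_{\lambda\circ\phi,v}=\Phi_{\lambda,\phi v}\ne0$.
Hence $x^{(s-s')/3}$ is a rational function, and $s=s'$.

Now let $p\ge5$.
The operator $\Lambda=(w_{1,1})_{(1)}$ commutes with $y$.
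It is semisimple on $U$, and its eigenvalues on $U^s$ are rational for $s\ne0$.
Let $U'$ be the subalgebra generated by its eigenvectors with irrational eigenvalues.
Then $U'\subset U^0$ and $yU'=U'$. It suffices to show that $U'=U^0$.

For $\alpha\in L$, set $q_m(\alpha)=p^{-1}\sum_j\zeta^{-mj}(g^j\alpha|\alpha)$.
This is half the norm of the projection of $\alpha$ to $\h_{\zeta^m}\oplus\h_{\zeta^{-m}}$.
The eigenvalues of $\Lambda$ on $M(1)\otimes e^\alpha$ lie in $q_1(\alpha)+\Z$.
The numbers $q_1(\alpha)$ and $q_2(\alpha)$ are Galois conjugate, so $q_1(\alpha)$ is irrational whenever $q_1(\alpha)\ne q_2(\alpha)$.
Since $p\ge5$, the quadratic form $q_1-q_2$ is non-zero.

Let $K_0$ be the kernel of $K$ on $\h$. Then $V_L^{K_0}=V_{L_0}$ for a full sublattice $L_0$.
For $v\in V_{L_0}$, set $[v]=\sum_{k\in K/K_0}kv$.
The space $U^0$ is spanned by the vectors $[v]$ with $v\in M(1)\otimes e^\beta$ homogeneous and $\beta\in L_0$. Fix such a vector $v$.
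Choose $\alpha\in L_0$ with $q_1(\alpha)\ne q_2(\alpha)$ and with trivial stabilizer in $K/K_0$.
For a large integer $t$, both $q_1(t\alpha)$ and $q_1(\beta-t\alpha)$ are irrational.

As $M(1)\otimes e^\beta$ is an irreducible $M(1)$-module, $v$ is a sum of products $a_{(j)}b$ of the same weight as $v$, with homogeneous $a\in M(1)\otimes e^{t\alpha}$ and $b\in M(1)\otimes e^{\beta-t\alpha}$.
If $k\ne k'$ in $K/K_0$ and $t$ is large, then the norm of $k(t\alpha)+k'(\beta-t\alpha)$ exceeds twice the weight of $v$. Hence $(ka)_{(j)}(k'b)=0$.
Therefore $[a_{(j)}b]=[a]_{(j)}[b]\in U'$, and $[v]\in U'$.
\end{proof}

\begin{proof}[Proof of Main Theorem 2]
Set $m=3$ if $p=3$, and $m=2$ if $p\ge5$.
The stated bound is equivalent to $\varepsilon=c(p+1)/24p\le m$.
Suppose that $\varepsilon>m$.
The weights of $U^s$ are at least $\varepsilon$ for $s\ne0$, so $z$ acts trivially on $U_m$.
Hence every conjugate $y$ of $z$ acts trivially on $U_m$.
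By Proposition \ref{P:detect}, $y$ preserves $U^0$.
The pointwise stabilizer of $U^0$ in the simple VOA $U$ is $\langle z\rangle$ (\cite{DM97}), so $y$ normalizes $\langle z\rangle$.
Since $y$ has order $p$, it commutes with $z$.
Thus all conjugates of $z$ commute with each other, contrary to the assumption.
\end{proof}

\end{document}
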